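\documentclass[oneside,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{recollection}[theorem]{Recollection}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Aff}{\mathbf{A}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\HZ}{\mathrm{H}\mathbf{Z}}
\newcommand{\kgl}{\mathrm{kgl}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KH}{\mathrm{KH}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\DM}{\mathrm{DM}}
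\newcommand{\Pure}{\mathrm{Pure}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\bd}{\mathrm{bd}}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\tfib}{tfib}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}

\title{Weight filtrations at the characteristic without resolvability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Annala and Pstr\k{a}gowski constructed weight filtrations on $\kgl$-linear cohomology theories over an affine Dedekind scheme. They invert no primes, but their filtration is defined only on resolvable motives. We extend it to all geometric motives and show that it is finite on each cohomology group, with bounds of the form found by Deligne. The result also holds for $\MGL$-linear theories. The base may be any finite-dimensional noetherian scheme, provided that its residue fields at points of mixed characteristic have bounded degree of imperfection.

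We use neither resolution of singularities nor alterations. Over imperfect fields and over Dedekind schemes of dimension one, we exhibit smooth curves whose motives are not resolvable. Along the way we prove a semipurity theorem for motivic cohomology over singular bases of characteristic $p$. We also show that weight filtrations are preserved by all stable cohomology operations, linear or not.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article shows that integral cohomology theories carry finite weight filtrations on all smooth schemes, and with compact supports on all separated schemes of finite type, whether or not a good compactification exists. The case of interest is that of $p$-adic and $p$-torsion theories over a base on which $p$ is not invertible.

Weight filtrations on the cohomology of motives go back to Bondarko, who constructed a bounded Chow weight structure on geometric motives over a perfect field, with the exponential characteristic inverted \cite{Bon10,Bon11}. There are relative versions \cite{BI,BL} and a spectral refinement \cite{HP}. All of these invert the residual characteristics, because they rest on alterations. Two approaches are known at the characteristic.
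\begin{enumerate}
\item Annala and Pstr\k{a}gowski \cite[Theorem 1.1]{AP} treat $\kgl$-linear theories over an affine Dedekind scheme. They restrict to \emph{resolvable} motives, the thick subcategory generated by twists of smooth projective schemes.
\item Bondarko and Kumallagov \cite{BK} generate a weight structure on Voevodsky's large category over a perfect field by all smooth varieties; see also \cite{Bon13}. This needs no compactification, and it bounds the weights of a smooth variety from above. It does not by itself bound them from below, which is needed for a finite and exhaustive filtration.
\end{enumerate}
We use a weight structure of the second kind on modules over $\MGL$, $\kgl$ or $\HZ$, and prove the lower bound. The main input is the work of Bachmann, Elmanto and Morrow on the motivic cohomology of singular schemes \cite{BEM}. For $\MGL$ we also use the Hopkins--Morel equivalence at the characteristic, recently proved by Bachmann and Hopkins \cite{BH}. On resolvable motives, the passage from $\kgl$ to $\MGL$ is a direct consequence of their theorem, as anticipated in \cite{AP}, and we claim no credit for it.

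\subsection{Statement of results}

Let $S$ be a noetherian scheme of finite dimension, and let $A$ be one of $\MGL$, $\kgl$ and $\HZ$. A \emph{motive} is an object of $\DM^A_S:=\mathrm{Mod}_A(\SH_S)$, and $\tw b$ denotes $\Sigma^{2b,b}$. A smooth $S$-scheme $U$ has a motive $M(U)$. A separated morphism $f\colon Y\to S$ of finite type has a compactly supported cohomological motive $h_c(Y):=f_!A$. We say that a motive $M$
\begin{enumerate}
\item is \emph{geometric} if it lies in the thick subcategory generated by all the $M(U)\tw b$;
\item has \emph{weights $\geq0$} if the cohomology with supports $M^{a,b}_T(V)$ vanishes for $a>2b$, for every smooth $S$-scheme $V$ and every closed $T\subseteq V$;
\item has \emph{weights $\leq0$} if $\map(M,N)$ is connective for every $N$ of weights $\geq0$.
\end{enumerate}
It has \emph{weights in $[a,b]$} if $M[-a]$ has weights $\geq 0$ and $M[-b]$ has weights $\leq0$. It is \emph{bounded} if this holds for some integers $a,b$, and \emph{pure} if it holds for $a=b=0$. This defines full subcategories
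\[
\Pure^A_S\subseteq\DM^A_{S,\bd}\subseteq\DM^A_S .
\]

Call a point $s\in S$ \emph{mixed} if $\kappa(s)$ has characteristic $p>0$ and $p$ is not nilpotent in $\Oc_{S,s}$. Put
\[
e(S):=\sup_{s\text{ mixed}}\log_p[\kappa(s):\kappa(s)^p],
\]
with $e(S)=0$ if there are no mixed points. Thus $e(S)=0$ for every scheme over a field, perfect or not, and for every Dedekind scheme with perfect residue fields at closed points. It is finite for every scheme of finite type over one of these.

\begin{theorem}\label{thm:main}
Let $\Cc$ be a stable $\infty$-category with a $t$-structure, and let $E$ be an exact functor, covariant or contravariant, from $\DM^A_S$ to $\Cc$.
\begin{enumerate}
\item There is a unique exact functor $W_*E$ from $\DM^A_{S,\bd}$ to $\Fil_\uparrow(\Cc)$, equipped with a map to the constant filtration on $E$, which on pure motives $P$ is the Whitehead tower $\tau_{\geq-*}E(P)\to E(P)$.
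\item If $e(S)<\infty$, then every geometric motive is bounded. Hence $W_*E$ is defined on all geometric motives.
\item Suppose that $S$ is smooth over a Dedekind scheme, or is a regular scheme over a field. Then twists of motives of smooth proper $S$-schemes are pure, so resolvable motives are bounded. For $A=\kgl$ and $S$ affine Dedekind, the restriction of $W_*E$ to resolvable motives is the filtration of \cite[Theorem 1.1]{AP}.
\end{enumerate}
\end{theorem}

Part (1) is formal. Part (3) needs no assumption on $e(S)$, and shows that Theorem~\ref{thm:main} contains the theorem of Annala and Pstr\k{a}gowski. The substance is part (2), which we prove in the following quantitative form.

\begin{theorem}\label{thm:bound}
Assume that $e=e(S)$ is finite. Let $Y$ be a dense open subscheme of a proper $S$-scheme of Krull dimension $d$. Then $h_c(Y)$ has weights in $[-d-e,0]$. If $Y$ is smooth over $S$, the same holds for $M(Y)$.
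\end{theorem}

Over a field the interval is $[-\dim Y,0]$. This is optimal, since $M(\mathbf G_m^d)$ has both $A$ and $A\tw d[-d]$ as summands. For $E\in\DM^A_S$, write
\[
E^m(Y)=\pi_{-m}\map(M(Y),E),\qquad E^m_c(Y)=\pi_{-m}\map(A,h_c(Y)\otimes E),
\]
where $Y$ is smooth in the first formula. We filter these groups by the images of the homotopy groups of $W_*$.

\begin{corollary}\label{cor:deligne}
In the situation of Theorem~\ref{thm:bound}, the weight filtrations have the form
\begin{gather*}
0=W_{m-1}\subseteq W_m\subseteq\dots\subseteq W_{m+d+e}=E^m(Y),\\
0=W_{m-d-e-1}\subseteq W_{m-d-e}\subseteq\dots\subseteq W_m=E^m_c(Y).
\end{gather*}
The first is natural for all maps of smooth $S$-schemes. The second is natural for proper pullback and open pushforward.
\end{corollary}

The theories considered in \cite{AP}, among them de Rham, crystalline and prismatic cohomology and $\mathrm{TC}$, are $\kgl$-modules $E$ in non-$\Aff^1$-invariant motivic spectra. They define exact functors on $\DM^{\kgl}_S$ by restriction, and the value on $M(U)$ is the $\Aff^1$-colocalized cohomology $E^\dagger(U)$ of \cite[\S6]{AHI}. Over a Dedekind base with $e(S)<\infty$, we thus get a finite weight filtration on the cohomology groups of $E^\dagger(U)$ for every smooth $U$. For de Rham cohomology of the complement of a projective sncd pair, it is the d\'ecalage of the pole-order filtration, by Theorem~\ref{thm:main}(3) and \cite[Theorem 1.3]{AP}.

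The enlargement of the domain is strict, whatever the status of resolution of singularities. Strong resolution would make all geometric motives over a \emph{perfect} field resolvable. (A proof of resolution is announced in \cite{Tian}; we do not rely on it.) What to expect over other bases is left open in \cite[Remark 3.7]{AnSaSu}. Proposition~\ref{prop:nonres} gives a smooth curve with non-resolvable motive over every imperfect field and every connected Dedekind scheme of dimension one.

To prove Theorem~\ref{thm:bound} we choose an arbitrary, usually singular, compactification $\overline Y$. Maps from a smooth scheme $V$ to $h_c(\overline Y)$ are computed by the cohomology of $V\times_S\overline Y$, and we need a vanishing range that is independent of $V$. Motivic cohomology vanishes in negative weights, and in degrees above the weight plus the dimension. These two facts give a uniform range at the points of $V$ whose residue fields are separable over those of $S$. Inseparable points cause the error term $e$. In equal characteristic we remove it by a semipurity theorem over singular bases, Theorem~\ref{thm:semipurity}. The link between lower bounds on weights and vanishing theorems of Weibel type appears for $K$-motives in \cite{BL}, where weights are used to prove vanishing. We argue in the other direction.

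Finally, the filtration of \cite{AP} is a priori natural only for $\kgl$-linear maps of cohomology theories. This restriction can also be removed.

\begin{theorem}\label{thm:operations}
There is a $t$-structure $\tau^w$ on $\SH_S$ such that, for every $E\in\DM^A_S$ and every smooth $U$ with $M(U)$ bounded, the weight filtration on $\map(M(U),E)$ is naturally equivalent to
\[
\map_{\SH_S}(\Sigma^\infty U_+,\tau^w_{\geq-*}E).
\]
In particular, it is functorial for all maps of the underlying motivic spectra, such as Steenrod and Landweber--Novikov operations.
\end{theorem}

\begin{remark}
Pure motives need not be geometric, and we prove no finite generation statement for the graded pieces. We also do not prove that the filtration is multiplicative, or that geometric motives are bounded when $e(S)=\infty$. See \S\ref{ss:open}.
\end{remark}

\subsection{Notation and conventions}

We index $t$-structures homologically, write $\map$ for mapping spectra, and put $\Fil_\uparrow(\Cc)=\Fun(\Z,\Cc)$. Smooth morphisms are separated and of finite presentation. The spectra $\MGL$, $\kgl$ and $\HZ$ are pulled back from $\Spec\Z$. We freely use the six operations, localization, nil-invariance and continuity for $\SH$; see \cite{CD} and \cite[Appendix C]{Hoy}.

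Let $X$ be a qcqs scheme, let $Z\subseteq X$ be closed with quasi-compact complement, and let $N$ be a motivic spectrum over $X$ or over a base of $X$. We write
\[
\Gamma(X,N)=\map(\mathbf 1_X,N|_X),\qquad \Gamma_Z(X,N)=\fib\big(\Gamma(X,N)\to\Gamma(X-Z,N)\big).
\]
Both preserve colimits in $N$. If the space of $X$ is noetherian and $x\in X$, we put
\[
\Gamma_x(X,N)=\varinjlim_{X'\ni x}\Gamma_{\overline{\{x\}}\cap X'}(X',N)\simeq\Gamma_{\{x\}}(\Spec\Oc_{X,x},N),
\]
where $X'$ runs over the open neighbourhoods of $x$.

\section{Construction of the weight filtration}

The arguments of this section are standard. Note that $N$ has weights $\geq m$ precisely when all the spectra $\Gamma_T(V,N\tw b)$ are $m$-connective. The first lemma lets us test this at points.

\begin{lemma}\label{lem:points}
Let $X$ be a scheme whose underlying space is noetherian, let $N\in\SH_X$, and let $Z\subseteq X$ be closed. If $\Gamma_x(X,N)$ is $m$-connective (resp.\ zero) for all $x\in Z$, then so is $\Gamma_Z(X,N)$.
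\end{lemma}

\begin{proof}
Let $\alpha\in\pi_i\Gamma_Z(X,N)$ with $i<m$ (resp.\ $i$ arbitrary), and let $x$ be a generic point of $Z$. Then $\alpha$ vanishes on a neighbourhood $X'$ of $x$, so it lifts to $\pi_i\Gamma_{Z-X'}(X,N)$. This group is zero by noetherian induction.
\end{proof}

If $T$ is closed in a smooth $S$-scheme $V$ of relative dimension $n$, then relative purity and the orientation of $A$ give
\begin{equation}\label{eq:BM}
h_c(T)\tw n\simeq M(V)/M(V-T),\qquad \map(h_c(T),N)\simeq\Gamma_T(V,N\tw n).
\end{equation}
In particular $M(V)\simeq h_c(V)\tw n$.

\begin{lemma}\label{lem:upper}
For every separated $S$-scheme $Y$ of finite type and every $b$, the motive $h_c(Y)\tw b$ is geometric and has weights $\leq0$.
\end{lemma}

\begin{proof}
If $Y$ is closed in a smooth $S$-scheme, this follows from \eqref{eq:BM}. In general $Y$ has a finite stratification by such schemes. Both properties are stable under extensions, so we conclude using the localization sequences $h_c(Y-Z)\to h_c(Y)\to h_c(Z)$.
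\end{proof}

The next lemma is a case of Pauksztello's theorem \cite[Theorem 5]{Pau}, which is used in the same way in \cite{BK}.

\begin{lemma}\label{lem:ws}
The motives of weights $\leq0$ and of weights $\geq0$ form a weight structure on $\DM^A_S$. Both classes are stable under the twists $\tw b$.
\end{lemma}

\begin{proof}
Only the existence of weight decompositions needs an argument. Let $G$ run over the compact objects $(M(V)/M(V-T))\tw b$. Given $M=M_0$, let $M_{r+1}$ be the cofibre of the sum of all maps $G[i]\to M_r$ with $i\leq0$. By compactness, $\varinjlim M_r$ has weights $\geq1$.

Put $F_r=\fib(M\to M_r)$. Then $F_0=0$, and $F_{r+1}/F_r$ is a sum of objects $G[i]$ with $i\le 0$. So if $N$ has weights $\geq0$, the spectra $\map(F_r,N)$ are connective and the transition maps are surjective on $\pi_0$. Their limit is therefore connective, which shows that $\varinjlim F_r$ has weights $\leq0$.
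\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The subcategory $\DM^A_{S,\bd}$ is thick, hence idempotent complete. It inherits a bounded weight structure with heart $\Pure^A_S$. For such a category, restriction to the heart is an equivalence from exact functors to additive functors with any given stable target \cite[Theorem 2.2.9 and Remark 2.1.18]{ES}. We apply this in a larger universe. As in \cite{AP}, the additive functor $\tau_{\geq-*}E$ on the heart and its map to $E$ therefore extend uniquely.
\end{proof}

\begin{lemma}\label{lem:finite}
Let $E$ be covariant and let $M$ have weights in $[a,b]$. Then $\pi_{-m}W_nE(M)$ vanishes for $n<m+a$, and maps isomorphically to $\pi_{-m}E(M)$ for $n\geq m+b$. For contravariant $E$, the same holds with $(a,b)$ replaced by $(-b,-a)$.
\end{lemma}

\begin{proof}
Weight decompositions exhibit $M$ as a finite extension of objects $P_i[i]$ with $P_i$ pure and $a\leq i\leq b$ \cite[\S1.5]{Bon10}. Hence $W_nE(M)$ lies in $\Cc_{\geq a-n}$, and the cofibre of $W_nE(M)\to E(M)$ lies in $\Cc_{\leq b-n-1}$. This gives both claims. A contravariant functor reverses the shifts.
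\end{proof}

\section{Boundedness of weights}

In this section we prove Theorem~\ref{thm:bound} and complete the proof of Theorem~\ref{thm:main}.

\subsection{Motivic cohomology of singular schemes}

We first list the facts about $\HZ$ that we use.

\begin{recollection}[{\cite[Theorem 1.1 and \S1.2]{BEM}}]\label{rec:BEM}
For every qcqs scheme $X$, the pullback of $\HZ$ to $X$ is the zeroth slice of $\KGL_X$. Moreover:
\begin{enumerate}
\item $\Gamma(X,\HZ\tw b)=0$ for $b<0$, as for any zeroth slice, and $\Gamma(X,\HZ)\simeq\mathrm R\Gamma_{\mathrm{cdh}}(X,\Z)$.
\item $\Gamma(-,\HZ\tw b)$ is a finitary cdh sheaf.
\item $\KH(X)$ has a natural $\mathbf N$-indexed filtration $\Fil^b$ with graded pieces $\Gamma(X,\HZ\tw b)$. If $X$ has valuative dimension at most $v$, then $\Fil^b$ is $(b-v)$-connective.
\item On $\F_p$-schemes, $\Gamma(X,\HZ\tw b)/p\simeq\mathrm R\Gamma_{\mathrm{cdh}}(X,\Omega^b_{\log})[b]$.
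\end{enumerate}
\end{recollection}

\begin{recollection}\label{rec:HM}
Over $\Z$, the spectra $\MGL$, $\kgl$ and $\HZ$ are very effective. There are equivalences $\kgl/\beta\simeq\HZ$ \cite{Bac} and $\MGL/(t_1,t_2,\dots)\simeq\HZ$ \cite[\S1.2]{BH}. Here $\beta$ has bidegree $(2,1)$, and $t_r$ is a generator of the Lazard ring of bidegree $(2r,r)$.
\end{recollection}

The following reduction is modelled on the proof of \cite[Lemma 2.1]{AP}.

\begin{lemma}\label{lem:toHZ}
Let $X$ be noetherian of finite dimension and let $Z\subseteq X$ be closed. If $\Gamma_Z(X,\HZ\tw b)$ is $m$-connective for all $b$, then so is $\Gamma_Z(X,A\tw b)$.
\end{lemma}

\begin{proof}
We claim that $I=\fib(A\to\HZ)$ is built by colimits and extensions from the $A\tw r$ with $r\geq1$. For $\HZ$ and $\kgl$ this is clear. For $\MGL$, put $Q_r=\MGL/(t_1,\dots,t_r)$ and $I_r=\fib(\MGL\to Q_r)$. Then $I=\varinjlim I_r$ and $I_r/I_{r-1}\simeq Q_{r-1}\tw r$, and $Q_{r-1}$ is built by finite colimits from non-negative twists of $\MGL$. This proves the claim.

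By Proposition~\ref{prop:conn}, the conclusion of the lemma holds for $b\gg0$. If it holds for all twists greater than $b$, then $\Gamma_Z(X,I\tw b)$ is $m$-connective by the claim. The cofibre sequence $I\to A\to\HZ$ then gives the conclusion for $b$.
\end{proof}

\subsection{Regular schemes}

We next compare with resolvable motives.

\begin{recollection}[Absolute purity]\label{rec:purity}
Let $X$ be a finite-dimensional regular noetherian scheme which lies over a field or is smooth over a Dedekind scheme. For a point $x\in X$ of codimension $c$,
\[
\Gamma_x(X,\HZ\tw b)\simeq\Gamma(\Spec\kappa(x),\HZ\tw{b-c}).
\]
Over a field this is \cite[Appendix C]{DFJK}. The second case reduces to the first by smooth base change and the equivalence $i^!\HZ\simeq\HZ\tw{-1}$, where $i$ is the closed point of a discrete valuation ring \cite{Spi18,FS}.
\end{recollection}

\begin{proposition}\label{prop:pure}
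Let $Y$ be a proper $S$-scheme which is regular and lies over a field, or is smooth over a Dedekind scheme. Then $h_c(Y)$ is pure.
\end{proposition}

\begin{proof}
It has weights $\leq0$ by Lemma~\ref{lem:upper}. For $T$ closed in a smooth $S$-scheme $V$, base change gives
\[
\Gamma_T(V,h_c(Y)\tw b)\simeq\Gamma_{T\times_SY}(V\times_SY,A\tw b).
\]
To see that this is connective, we may take $A=\HZ$ by Lemma~\ref{lem:toHZ}, and work at one point of $V\times_SY$ by Lemma~\ref{lem:points}. Recollection~\ref{rec:purity} applies to $V\times_SY$. For a field $K$, the spectrum $\Gamma(\Spec K,\HZ\tw j)$ is zero if $j<0$ and $j$-connective if $j\geq0$, so it is always connective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(3)]
Proposition~\ref{prop:pure} and \eqref{eq:BM} show that twists of motives of smooth proper $S$-schemes are pure. So are their extensions and retracts, which include the perfect pure motives of \cite{AP}. The restriction of $W_*E$ to resolvable motives thus has the property that characterizes the filtration of \cite[Theorem 1.1]{AP}.
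\end{proof}

\subsection{Semipurity over a singular base}

On a smooth variety, motivic cohomology of weight $b$ is unchanged by removing a closed subset of codimension greater than $b$. We prove a relative version in characteristic $p$, over a base with arbitrary singularities. We use three known results.

\begin{recollection}\label{rec:val}
Let $R$ be a valuation ring of characteristic $p$.
\begin{enumerate}
\item Smooth $R$-algebras have homotopy invariant $K$-theory and no negative $K$-groups \cite[\S2]{AMM}. By Jouanolou's trick, $\KH(X)$ is therefore connective for every smooth quasi-affine $R$-scheme $X$.
\item The modules $\Omega^b_{R/\F_p}$ are torsion free, by a theorem of Gabber and Ramero; see \cite[\S2]{KM}. Henselian valuation rings are local for the cdh topology. So if $R$ is henselian, Recollection~\ref{rec:BEM}(4) shows that $\Gamma(\Spec R,\HZ\tw b)/p$ is concentrated in degree $b$, and that its homotopy group injects into that of the fraction field.
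\end{enumerate}
\end{recollection}

\begin{recollection}[{Bloch--Ogus--Gabber \cite[\S\S2, 5]{CTHK}}]\label{rec:BOG}
Let $k$ be an infinite field and $F\in\SH_k$. Let $X$ be a connected smooth $k$-scheme with generic point $\xi$. The Cousin complex of $F$ is exact on every local scheme of $X$. In particular, if $x\in X$ has codimension $c\geq1$, then $\pi_i\Gamma_x(X,F)$ is a quotient of $\bigoplus_y\pi_{i+1}\Gamma_y(X,F)$, where $y$ runs over the generizations of $x$ of codimension $c-1$. By induction, if $\Gamma_\xi(X,F)$ is concentrated in degree $q$, then $\Gamma_x(X,F)$ is concentrated in degree $q-c$. The extension $\kappa(x)/k$ need not be separable.
\end{recollection}

\begin{theorem}[Semipurity]\label{thm:semipurity}
Let $Y$ be a noetherian $\F_p$-scheme of finite dimension, and let $V\to Y$ be smooth of relative dimension $n$. Let $T\subseteq V$ be a closed subset whose fibres over $Y$ have dimension at most $n-c$. Then
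\[
\Gamma_T(V,\HZ\tw b)=0\qquad\text{for all }b<c.
\]
\end{theorem}

We reduce to valuation rings, where a degenerate spectral sequence lets us import the statement from $K$-theory. This general method is taken from \cite{KM,BEM}.

\begin{proof}
We may assume $b\geq0$, by Recollection~\ref{rec:BEM}(1).

\emph{Step 1: reduction to a valuation ring.} The presheaf $Y'\mapsto\Gamma_{T_{Y'}}(V_{Y'},\HZ\tw b)$ on $Y$-schemes is a finitary cdh sheaf. Since $Y$ has finite valuative dimension, such a sheaf is zero if it vanishes on all henselian valuation rings over $Y$ \cite[\S2.4]{EHIK}. A valuation ring is the filtered union of its intersections with the finitely generated subfields of its fraction field. These are valuation rings of finite rank, over which it is faithfully flat. The pair $(V,T)$ descends to one of them, together with the bound on fibre dimensions. It is therefore enough to prove the statement over a valuation ring $R$ of finite rank.

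The space of $V$ is now noetherian. By Lemma~\ref{lem:points}, it suffices to show that $\Gamma_x(V,\HZ\tw b)=0$ whenever $x$ has codimension $c>b$ in its fibre. After localizing $R$ and shrinking $V$, we may assume that $V$ is affine, that $x$ lies in the closed fibre $V_k$, and that $V_k$ is connected. If $R$ is a field, Recollection~\ref{rec:purity} gives the result. So assume that $R$ has positive rank. Let $i\colon\Spec k\to\Spec R$ be the closed point and put $F=i^!\HZ\in\SH_k$. Then
\[
\Gamma_x(V,\HZ\tw b)\simeq\Gamma_x(V_k,F\tw b).
\]

\emph{Step 2: perfect residue fields.} If $k$ is perfect, the closure of $x$ is generically smooth. Homotopy purity then identifies $\Gamma_x(V_k,F\tw b)$ with the colimit of the spectra $\Gamma(T',F\tw{b-c})$, where $T'$ runs over the small affine open subsets of that closure. Each $T'$ is the closed fibre of a smooth $R$-scheme $\widetilde T$. Since $b<c$,
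\[
\Gamma(T',F\tw{b-c})\simeq\Gamma_{T'}(\widetilde T,\HZ\tw{b-c})=0.
\]

Universal homeomorphisms of $\F_p$-schemes induce equivalences on $\SH[1/p]$ \cite{EK}. For general $k$, base change to the perfection of $R$ therefore shows that $\Gamma_x(V,\HZ\tw b)[1/p]=0$. It remains to prove the vanishing modulo $p$ when $k$ is imperfect, and hence infinite.

\emph{Step 3: concentration in one degree.} Let $\xi$ be the generic point of $V_k$. The henselization $R'$ of $\Oc_{V,\xi}$ is a valuation ring with the same value group as $R$, because it is local and ind-\'etale over a Gauss extension of $R$. Its punctured spectrum is $\Spec R''$ for a localization $R''$, which is again a henselian valuation ring. For every $j\geq0$ we have
\[
\Gamma_\xi(V_k,F\tw j)/p\simeq\fib\big(\Gamma(\Spec R',\HZ\tw j)/p\to\Gamma(\Spec R'',\HZ\tw j)/p\big).
\]
By Recollection~\ref{rec:val}(2), both terms on the right lie in degree $j$ and the map is injective on $\pi_j$. The fibre thus lies in degree $j-1$. By Recollection~\ref{rec:BOG}, the spectrum
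\[
G^j:=\Gamma_x(V,\HZ\tw j)/p
\]
is concentrated in degree $j-c-1$.

\emph{Step 4: comparison with $K$-theory.} By Recollection~\ref{rec:BEM}(3), the spectrum $K:=\Gamma_x(V,\KGL)/p$ has an $\mathbf N$-indexed filtration with graded pieces $G^j$, and the connectivity of $\Fil^jK$ tends to infinity with $j$. By Step 3, $\Fil^jK$ is then $(j-c-1)$-connective, while $K/\Fil^jK$ lies in degrees $\leq j-c-2$. Hence
\[
\pi_{j-c-1}G^j\cong\pi_{j-c-1}K .
\]
By Recollection~\ref{rec:val}(1), $K$ is a filtered colimit of fibres of maps between connective spectra, so it is $(-1)$-connective. For $b<c$ we have $b-c-1\leq-2$, and therefore $G^b=0$.
\end{proof}

\subsection{Proof of boundedness}\label{ss:proof}

\begin{proof}[Proof of Theorem~\ref{thm:bound}]
The upper bound is Lemma~\ref{lem:upper}, and the claim for $M(Y)$ follows from the claim for $h_c(Y)$ by \eqref{eq:BM}. We prove the lower bound for $h_c(Y)$, first when $Y$ is proper.

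By Lemma~\ref{lem:points}, we must show that $\Gamma_t(V,h_c(Y)\tw b)$ is $(-d-e)$-connective for every smooth $V$ of some relative dimension $n$, every $t\in V$ and every $b$. Let $s\in S$ be the image of $t$, and put
\[
k=\kappa(s),\qquad K=\kappa(t),\qquad r=\trdeg(K/k),\qquad c=n-r=\dim\Oc_{V_s,t}.
\]

\emph{Step 1: choice of $V$.} For any motive $N$, \eqref{eq:BM} gives
\[
\Gamma_t(V,N\tw b)\simeq\varinjlim_T\map(h_c(T),N\tw{b-n}),
\]
where $T$ runs over the nonempty open subschemes of the reduced closure of $t$. As $b$ is arbitrary, we may replace $V$ by any smooth $S$-scheme that contains one such $T$ as a closed subscheme.

Choose elements of $K$ whose differentials form a basis of $\Omega_{K/k}$. For small $T$ they define an unramified map to an affine space over $S$. After shrinking $T$ again, this map is a closed immersion followed by an \'etale map \cite[18.4.7]{EGA}. We may thus assume that $n=\dim_K\Omega_{K/k}$. If $k$ is perfect, this gives $c=0$. If $s$ is mixed, it gives $c\leq e$, because
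\[
\dim_K\Omega_{K/k}\leq\dim_K\Omega_{K/\F_p}=r+\log_p[k:k^p].
\]

\emph{Step 2: a dimension count.} Let $X=Y\times_S\Spec\Oc_{V,t}$, and let $Z\subseteq X$ be the fibre over $t$. By base change and continuity,
\[
\Gamma_t(V,h_c(Y)\tw b)\simeq\Gamma_Z(X,A\tw b).
\]
Let $z\in Z$ have image $y\in Y_s$. The map $X\to Y$ is flat, and its fibre over $y$ is the spectrum of $\Oc_{V_s,t}\otimes_k\kappa(y)$. This ring is flat over $\Oc_{V_s,t}$. Its closed fibre $K\otimes_k\kappa(y)$ has dimension at most $\trdeg(\kappa(y)/k)$, which is the dimension of the closure of $y$ in $Y_s$. Two applications of the dimension formula for flat maps give
\[
\dim\Oc_{X,z}\leq\dim\Oc_{Y,y}+c+\trdeg(\kappa(y)/k)\leq d+c.
\]
Since $Y$ is proper, every point of $X$ specializes to a point of $Z$. Hence $\dim X\leq d+c$ and $\dim(X-Z)\leq d+c-1$. By Proposition~\ref{prop:conn}, for every very effective $B$ and every $b\geq0$,
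\begin{equation}\label{eq:estimate}
\Gamma_Z(X,B\tw b)\text{ is $(b-c-d)$-connective.}
\end{equation}

\emph{Step 3: small twists.} By Lemma~\ref{lem:toHZ}, it suffices to show that $\Gamma_Z(X,\HZ\tw b)$ is $(-d-e)$-connective for all $b$. It vanishes for $b<0$, so by \eqref{eq:estimate} it is always $(-d-c)$-connective. By Step 1, this is enough if $k$ has characteristic zero or $s$ is mixed.

In the remaining case a prime $p$ is nilpotent in $\Oc_{S,s}$. By nil-invariance we may replace $S$ by the reduction of $\Spec\Oc_{S,s}$, which is an $\F_p$-scheme. The closure $T$ of $t$ then lies in $V_s$ and has dimension $n-c$. For each open neighbourhood $V'$ of $t$, apply Theorem~\ref{thm:semipurity} to the closed subset $(T\cap V')\times_SY$ of $V'\times_SY$. In the colimit over $V'$ we find that $\Gamma_Z(X,\HZ\tw b)=0$ for $b<c$. For $b\geq c$ it is $(-d)$-connective by \eqref{eq:estimate}. This finishes the proper case.

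\emph{Step 4: the general case.} Let $Y$ be a dense open subscheme of a proper $S$-scheme $\overline Y$ of dimension $d$. The complement $\partial$ is proper of dimension at most $d-1$. So both outer terms of the cofibre sequence
\[
h_c(\partial)[-1]\to h_c(Y)\to h_c(\overline Y)
\]
have weights $\geq-d-e$, and the same is true of $h_c(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2) and Corollary~\ref{cor:deligne}]
By Nagata's theorem, Theorem~\ref{thm:bound} applies to every smooth $S$-scheme. Bounded motives form a thick subcategory that is stable under twists, so all geometric motives are bounded. The corollary is Lemma~\ref{lem:finite} for the functors $\map(-,E)$ and $\map(A,-\otimes E)$, combined with the functoriality of $M$ and $h_c$.
\end{proof}

\section{Further topics}

We now prove Theorem~\ref{thm:operations}, give examples beyond the resolvable case, and record some questions.

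\subsection{Cohomology operations}

Let $\SH_{S,w\geq0}$ consist of the motivic spectra $N$ for which all the $\Gamma_T(V,N\tw b)$ are connective. It is the preimage of a product of copies of $\mathrm{Sp}_{\geq0}$ under a colimit-preserving functor. Hence it is presentable and closed under colimits and extensions. By \cite[Proposition 1.4.4.11]{HA}, it is the connective part of a $t$-structure $\tau^w$. In the same way, the motives of weights $\geq0$ are the connective part of a $t$-structure $\tau^w$ on $\DM^A_S$. In the terminology of \cite{Bon10}, this is the $t$-structure adjacent to the weight structure.

\begin{lemma}\label{lem:texact}
The forgetful functor $\DM^A_S\to\SH_S$ is $t$-exact for $\tau^w$.
\end{lemma}

\begin{proof}
It preserves connective objects by definition. So it suffices to show that its left adjoint does too, that is, that $A\otimes-$ preserves $\SH_{S,w\geq0}$.

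Let $N\in\SH_{S,w\geq0}$, let $g\colon G\to S$ be smooth and proper, and let $\eta$ be a virtual vector bundle on $G$. Then
\[
g_\#\mathrm{Th}(\eta)\otimes N\simeq g_*\big(\mathrm{Th}(\eta-T_g)\otimes g^*N\big).
\]
The Thom twist is Zariski locally a Tate twist. Lemma~\ref{lem:points}, applied on the smooth schemes $V\times_SG$, therefore shows that this object lies in $\SH_{S,w\geq0}$. Now $\MGL$ is a colimit of Thom spectra over Grassmannians, so the claim holds for $\MGL$. It follows for $\HZ$ and $\kgl$, which are built by colimits from twists of $\MGL$. For $\HZ$ this is Recollection~\ref{rec:HM}. For $\kgl$ it holds because the Hopkins--Morel equivalence implies $\kgl\simeq\MGL/(t_2,t_3,\dots)$ for suitable generators \cite[\S5]{Spi10}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:operations}]
Let $P$ be pure. As $P$ has weights $\leq0$, the spectrum $\map(P,\tau^w_{\geq-n}E)$ is $(-n)$-connective. As $P$ is connective for $\tau^w$, the spectrum $\map(P,\tau^w_{<-n}E)$ lies in degrees $<-n$. Hence
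\[
\map(P,\tau^w_{\geq-n}E)\simeq\tau_{\geq-n}\map(P,E).
\]
By the uniqueness in Theorem~\ref{thm:main}(1), $\map(-,\tau^w_{\geq-*}E)$ is the weight filtration on all bounded motives. By Lemma~\ref{lem:texact}, the truncations may be formed in $\SH_S$.
\end{proof}

\subsection{Examples}

\begin{proposition}\label{prop:nonres}
Let $Z$ be a closed point of $\PP^1_S$ in one of the following situations.
\begin{enumerate}
\item $S=\Spec k$ and $\kappa(Z)=k(a^{1/p})$, where $p=\operatorname{char}k$ and $a\in k-k^p$.
\item $S$ is a connected Dedekind scheme of dimension one, and $Z$ is a rational point of a closed fibre.
\end{enumerate}
Then $M(\PP^1_S-Z)$ is not dualizable, and hence not resolvable.
\end{proposition}

\begin{proof}
By extension of scalars we may take $A=\HZ$. If the motive were dualizable, then by \eqref{eq:BM} and localization so would be the commutative algebra $B=h_c(Z)$. The diagonal $Z\to Z\times_SZ$ is a nil-immersion, so $B\otimes B\simeq B$. The dual $B^\vee$ is a $B$-module, so $B^\vee\simeq B^\vee\otimes B$.

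The unit $\HZ\to B$ becomes invertible after tensoring with $B$, and therefore so does its dual $B^\vee\to\HZ$. It follows that the composite $B^\vee\to\HZ\to B$ is an equivalence. Thus the unit exhibits $B$ as a nonzero summand of $\HZ$. Since $\pi_0\Gamma(S,\HZ)=\Z$, the unit is an equivalence. In case (1) this fails on $H^{1,1}$, where the unit induces $k^\times\to\kappa(Z)^\times$. In case (2) it fails at the generic point of $S$, where $B$ vanishes.
\end{proof}

The filtration can often be computed from a compactification that is regular but not smooth over $S$. Proposition~\ref{prop:pure} provides the pure motives needed for this in equal characteristic. The next result covers curves with arbitrary reduction in mixed characteristic.

\begin{proposition}\label{prop:surface}
Let $S$ be a Dedekind scheme all of whose residue fields are perfect. If $Y$ is a regular proper $S$-scheme of dimension at most two, then $h_c(Y)$ is pure.
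\end{proposition}

\begin{proof}
We use the notation of \S\ref{ss:proof}, where now $c=0$, and write $\Phi=\Gamma_Z(X,-)$. By Lemma~\ref{lem:toHZ} and \eqref{eq:estimate}, it suffices to show that $\Phi(\HZ)$ and $\Phi(\HZ\tw1)$ are connective. Consider the cofibre sequence
\[
\Phi(\kgl\tw1)\to\Phi(\kgl)\to\Phi(\HZ).
\]
The first term is $(-1)$-connective by \eqref{eq:estimate}. By Recollection~\ref{rec:BEM}(1), the second is $\Phi(\KGL)$. As $X$ is regular, this is the $G$-theory of $Z$, which is connective. Hence $\Phi(\HZ)$ is connective.

The group $\pi_0\Phi(\HZ)$ is generated by the unit classes of the connected components of $X$ contained in $Z$. These classes lift to $\pi_0\Phi(\kgl)$, so $\Phi(\kgl\tw1)$ is connective. Since $\Phi(\kgl\tw2)$ is connective by \eqref{eq:estimate}, so is $\Phi(\HZ\tw1)$.
\end{proof}

\begin{example}
Let $Y$ be a regular proper $S$-scheme which either lies over a field or is as in Proposition~\ref{prop:surface}. Let $D=D_1+\dots+D_r$ be a strict normal crossing divisor on $Y$, possibly with vertical components. Write $D_I=\bigcap_{i\in I}D_i$, with $D_\emptyset=Y$. Each $h_c(D_I)$ is pure, and localization gives $h_c(Y-D)\simeq\tfib_Ih_c(D_I)$. For covariant $E$ we obtain
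\[
W_*E(h_c(Y-D))\simeq\tfib_{I\subseteq\{1,\dots,r\}}\tau_{\geq-*}E(h_c(D_I)).
\]
So the right side depends only on the $S$-scheme $Y-D$. This extends the independence of compactification in \cite[Theorem 1.2]{AP} to pairs that need not be smooth over $S$.
\end{example}

\subsection{Open problems}\label{ss:open}

\begin{question}[Mixed characteristic]
\emph{Does Theorem~\ref{thm:semipurity} hold for every noetherian $Y$ of finite dimension?} This would remove $e(S)$ from all our statements. Our proof uses Recollection~\ref{rec:val}(2), whose analogue in mixed characteristic is tied to the conjectural key hypothesis of \cite{BEM}.
\end{question}

\begin{question}[Finiteness]
\emph{Does every geometric motive have a weight decomposition whose terms are geometric?}
\end{question}

\begin{question}[Products]
\emph{Over a perfect field, are the motives of weights $\geq0$ closed under tensor products?} If so, the weight filtration of an $A$-algebra would be multiplicative.
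\end{question}

\appendix

\section{Connectivity of very effective spectra}

The following form of stable connectivity is known. Over a field it is due to Morel; for general bases see \cite{Dru}, and compare \cite[Theorem 1.1(1)]{BEM}. We include the standard argument in order to have the exact bound.

\begin{proposition}\label{prop:conn}
Let $X$ be a noetherian scheme of finite dimension, let $B\in\SH_X$ be very effective, and let $b\geq0$. Then $\Gamma(X,B\tw b)$ is $(b-\dim X)$-connective.
\end{proposition}

\begin{proof}
The spectrum $B\tw b[-b]=B\otimes\mathbf G_m^{\wedge b}$ is very effective, so we may take $b=0$. The conclusion is stable under colimits and extensions, so we may take $B=\Sigma^\infty V_+$ with $V$ smooth.

Consider the noetherian schemes $U$ that are cofiltered limits of smooth $X$-schemes along affine \'etale maps. We evaluate presheaves on them by taking colimits. Call a presheaf of spectra $G$ on smooth $X$-schemes \emph{good} if $G(U)$ is $(-\dim U)$-connective for all such $U$. Connective presheaves are good, and so are filtered colimits of good presheaves.

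If $G$ is good, then so is $|G(-\times\Delta^\bullet)|$. Indeed, on $U$ the $n$th layer of the skeletal filtration is a retract of $G(U\times\Aff^n)[n]$. The Nisnevich sheafification of $G$ is good as well. Indeed, the stalks of $\pi_{-q}G$ on $U$ vanish at points of codimension less than $q$, so the Nisnevich cohomology of this sheaf vanishes above degree $\dim U-q$; see \cite[\S3]{CM}. The descent spectral sequence then gives the claim. Motivic localization $L$ is the colimit of the alternating iterates of these two operations, so it preserves good presheaves.

Finally, put $G_n=L\Sigma^\infty_{S^1}(\mathbf G_m^{\wedge n}\wedge V_+)$, which is good. Then
\[
\Gamma(X,\Sigma^\infty V_+)\simeq\varinjlim_n\,(\Omega^n_{\PP^1}G_n)(X)[n].
\]
The $n$th term is a retract of $G_n\big((\PP^1)^n\times X\big)[n]$, which is $(-\dim X)$-connective.
\end{proof}

\end{document}
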